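# Online Routing in Undirected Graphs with Capacity Two

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the online call admission problem, pairs of vertices of a known undirected $n$-vertex graph arrive one at a time. Each pair must immediately be rejected or connected by a path, without exceeding the edge capacities. The goal is to accept as many pairs as possible.

We give a randomized $\operatorname{polylog} n$-competitive algorithm for all graphs in which every edge has capacity at least $2$. The value $2$ is optimal, since a polynomial lower bound is known for capacity $1$. Previous polylogarithmic ratios for general graphs required capacity $\Omega(\log n/\log\log n)$, and for constant capacity $c$ the best ratio was $n^{O(1/c)}$.

## 1 Introduction

This paper concerns routing requests that arrive over time. An undirected $n$-vertex graph $G$ with integer edge capacities is known in advance, and requests $(s_1,t_1),(s_2,t_2),\dots$ are revealed one by one. Each request is either rejected or assigned an $s_i$–$t_i$ path, and the decision is final. No edge may lie on more paths than its capacity. An algorithm is *$\rho$-competitive* if, on every fixed sequence, its expected number of accepted requests is at least $1/\rho$ times the offline optimum.

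The difficulty of the problem depends on the smallest capacity $c$. For $c=\Omega(\log n)$, Awerbuch, Azar and Plotkin [AAP93] gave a deterministic $O(\log n)$-competitive algorithm. For smaller $c$ their method yields the ratio $c\cdot n^{O(1/c)}$, and they showed that deterministic algorithms cannot beat $n^{\Omega(1/c)}$.

At the other end, $c=1$ is the online Edge Disjoint Paths problem. Here Bartal, Fiat and Leonardi [BFL06] proved a lower bound of $n^{\Omega(1)}$ that holds even for randomized algorithms.

This leaves open whether randomization helps for constant capacities larger than $1$. To our knowledge, no ratio $n^{o(1)}$ was known for any constant $c$. Offline, the corresponding gap was closed by Chuzhoy [Chu16], who obtained a polylogarithmic approximation with congestion $14$, and by Chuzhoy and Li [CL16], who reduced the congestion to $2$. Both algorithms first solve a linear program over all the pairs and then build a routing structure around its solution, so they do not apply online.

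We show that capacity $2$ suffices online as well. An $\Omega(\log n)$ lower bound holds already on a line [ABFR94], so a polylogarithmic ratio is the most one can expect.

**Other related results.** With unit capacities, logarithmic or polylogarithmic ratios are known for trees [ABFR94, AGLR94], grids and densely embedded graphs [KT95], and expanders [KR96]. Chekuri, Khanna and Shepherd [CKS13] obtained a polylogarithmic online ratio in general graphs when an accepted request may be split among many paths. Offline, Rao and Zhou [RZ10] gave a polylogarithmic approximation with unit capacities in graphs of polylogarithmic edge connectivity.

**Our results and techniques.** Let $\mathsf{OPT}$ be the optimum of the fractional relaxation, in which request $i$ sends $x_i\le 1$ units of flow and $\sum_i x_i$ is maximized.

**Theorem 1.** *There is a randomized online algorithm that, in every $n$-vertex undirected graph with all edge capacities at least $2$, respects the capacities and accepts at least $\mathsf{OPT}/\operatorname{polylog} n$ requests in expectation.*

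The algorithm preprocesses the graph before any request arrives, and then handles each request in polynomial time. As is usual in competitive analysis, we do not bound the time spent on preprocessing. We have not optimized the exponent.

The starting point is the central idea of [Chu16]. There, an expander is embedded into a well-linked graph by representing its vertices as connected subgraphs and playing each round of the cut-matching game in a separate cluster. Congestion therefore does not accumulate over the rounds. In [Chu16] one such expander is built for a known set of terminals. We build them throughout the graph before the terminals are known, turn each into a nonblocking *switch*, and join the switches by disjoint *links*. The resulting network is highly connected and approximates the relevant cuts of $G$. We route in it with the following theorem.

**Theorem 2.** *There is $K=\operatorname{polylog} n$ such that every $K$-edge-connected graph $M$ with $\operatorname{poly}(n)$ edges admits a deterministic online algorithm with the following properties. It uses edge-disjoint paths. It accepts at least $\sum_i x_i/\operatorname{polylog} n$ requests, for all weights $x_i\in[0,1]$ such that the weight of the requests separated by any cut is at most the size of that cut.*

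A switch already uses some edges twice, so links and unknown terminals must be attached to it without a third unit of capacity. Links are merged into paths that the switch already owns. For terminals, we prepare three disjoint locations for each switch and choose one at random. A terminal outside the chosen location then finds a free unit of capacity around it.

Several ingredients come from earlier work:

- Simulating a better network by crossbars is the approach of [KT95] for grids.
- Serving one random class of requests is from [ABFR94], and the short-path greedy rule is from [KR96].
- Splitting a highly connected graph at random among cut-matching rounds is from [RZ10].
- The rerouting lemma of [CHR03] was used for congestion $2$ in [CL16].
- Claim 10 adapts the deletable-edge argument of Chekuri, Khanna and Shepherd, also used in work on the grid theorem.

## 2 Preliminaries and Notation

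**General Notation.** The input graph is simple and, without loss of generality, connected. We assume that $s_i\ne t_i$ and that $n$ is large. Auxiliary graphs may have parallel edges and always have $\operatorname{poly}(n)$ edges. For a vertex set $X$, let $\operatorname{out}(X)$ be the set of edges with exactly one endpoint in $X$, and let $\operatorname{vol}(X)$ be the sum of the degrees in $X$. Each edge consists of two *half-edges*, located at its two endpoints. We write $\partial X$ for the half-edges of $\operatorname{out}(X)$ that are located in $X$.

**Well-Linkedness and the Flow-Cut Gap.** Let $T$ be a set of objects located at vertices. We call $T$ *$\alpha$-well-linked* if every cut $(X,Y)$ has at least $\alpha\min\{|T\cap X|,|T\cap Y|\}$ edges. In that case, any demand with total at most $a$ at each object can be routed fractionally with congestion $O(a\log n/\alpha)$ [LR99, LLR95].

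An *expander* is a graph whose vertex set is $\frac12$-well-linked. In an expander of polylogarithmic degree, such a demand can be routed with congestion $a\cdot\operatorname{polylog} n$ on paths of polylogarithmic length [LR99].

**The Cut-Matching Game.** The game is played on an even number of nodes. In each round one player names a bisection, and the other answers with a perfect matching across it. The first player can force the union of the matchings to be an expander within $\gamma=O(\log^2 n)$ rounds [KRV09].

**Nonblocking Routing in Expanders.**

**Lemma 3.** *An $N$-vertex expander of maximum degree $\gamma$ has $\lfloor N/\operatorname{polylog} n\rfloor$ vertices, called ports, such that any sequence of disjoint pairs of ports can be connected online by vertex-disjoint paths.*

*Proof.* Cantor's network [Can71] has $r$ inputs, $r$ outputs and size $O(r\log^2 r)$. It is strictly nonblocking: an unused input can always be joined to an unused output by a path disjoint from the earlier ones. For each $i$, add a node adjacent to the $i$th input and the $i$th output. The expander contains every graph of size at most $N/(\gamma^{O(1)}\log N)$ as a minor [CN19]. Take a minor model of the network, and choose one port in the branch set of each added node. ∎

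**Hierarchical Decompositions.**

**Theorem 4** ([Räc02, BKR03]). *Every connected graph $G$ has a rooted tree of vertex sets, called clusters, of depth $h=O(\log n)$. The root is $V(G)$, the leaves are singletons, and the children of every other cluster partition it properly. For each non-leaf cluster $Z$, the set $T_Z=\bigcup_{Z'\text{ child of }Z}\partial Z'$ is $\alpha$-well-linked in $G[Z]$, where $\alpha=1/\operatorname{polylog} n$ and $\alpha\le1$.*

In particular, $\partial Z\subseteq T_Z$ and every cluster is connected. The standard proof of the next lemma is recalled in Appendix B.

**Lemma 5.** *Suppose a demand has all its endpoints in a cluster $S$, and each cluster $Z\subsetneq S$ separates at most $|\operatorname{out}(Z)|$ units of it. Then it can be routed fractionally in $G[S]$ with congestion $\beta=\operatorname{polylog} n$.*

**Path-of-Sets Systems.** We use the following form of the strong path-of-sets theorem, which refines the good families of [Chu16].

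**Theorem 6** ([CC16]). *There is a constant $c$ such that every graph of treewidth $\tau\ge c\,w\,r^c\log^c\tau$ contains disjoint connected sets $S_1,\dots,S_r$ and $w$ vertex-disjoint paths, called lanes, with the following properties. Each lane traverses $S_1,\dots,S_r$ in order. Let $A_j$ be the set of vertices at which the lanes enter $S_j$, with $A_1$ the set of their first vertices. Then any two equal-sized subsets of $A_j$ are joined by vertex-disjoint paths inside $S_j$.*

The following rerouting lemma is proved in Appendix C.

**Lemma 7** ([CHR03]). *Let $\mathcal P$ be a set of edge-disjoint paths with distinct last vertices. Suppose a vertex set $I$ is joined by edge-disjoint paths to distinct last vertices of $\mathcal P$. Then there is $\mathcal P'\subseteq\mathcal P$ with $|\mathcal P'|=|I|$ such that $I$ is joined one-to-one to the last vertices of $\mathcal P'$ by paths that are edge-disjoint from each other and from $\mathcal P\setminus\mathcal P'$.*

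**Probabilistic Tools.** Besides Chernoff bounds, we use three facts.

* **(T1)** A weighted graph with $\operatorname{poly}(n)$ vertices and minimum cut $\lambda$ has $n^{O(j)}$ cuts of value at most $j\lambda$, for $j\geq 1$ [KS96]. Hence, if each cut of value $s$ fails with probability $e^{-\eta s}$, and $\eta\lambda$ is a large enough multiple of $\log n$, then no cut fails except with probability $1/\operatorname{poly}(n)$.
* **(T2)** A sum of indicators with mean $\mu$ and a dependency graph of maximum degree $D$ is below $2\mu/3$ with probability $e^{-\Omega(\mu/(D+1))}$ [Jan04].
* **(T3)** Suppose the vector $(1-\varepsilon)\mathbf 1$ lies in the independent set polytope of a matroid. Then there is a random set $R$ with independent complement such that each element lies in $R$ with probability at most $\varepsilon$, and $\Pr[|R\cap J|\ge t]\le2^{-t}$ for all $J$ and $t\ge6\varepsilon|J|$. This is swap rounding [CVZ10] applied to the dual matroid.

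## 3 The Algorithm

### 3.1 The Starting Point

We first bound the capacities. Call a request *wide* if its endpoints are joined by a path whose edges all have capacity at least $n^3$.

With probability $\frac12$ we serve only wide requests. For them we run the algorithm of [AAP93] on the edges of capacity at least $n$; it is $O(\log n)$-competitive against the fractional optimum (see [BN09]). The remaining edges carry at most $n^3$ units of flow in total. Moving this flow onto wide paths at most doubles the congestion, so ignoring these edges costs a factor $2$.

Otherwise we serve only requests that are not wide. Each of their flow-paths uses an edge of capacity below $n^3$, so their total flow is at most $n^5$. We may therefore truncate all capacities at $n^5$.

Next, replace each edge of capacity $u$ by $\lfloor u/2\rfloor\ge u/3$ parallel edges. We allow the algorithm to use each new edge twice, and compare it with flows that use each new edge once.

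Finally, replace each vertex of degree $d$ by a bounded-degree expander on $d$ vertices, one for each incident edge. Map each endpoint of an arriving request to a uniformly random vertex of its expander. A feasible flow has request weight at most $d$ at a vertex of degree $d$. So, with probability at least $\frac12$, every new vertex receives weight $O(\log n)$, and the flow can be routed in the new graph with polylogarithmic congestion. Paths in the new graph project back to the old one.

It thus suffices to treat a connected graph $G$ of constant maximum degree $\Delta$. Fix the request sequence and weights $x_i\in[0,1]$ that can be routed fractionally with congestion $1$. We must accept $\sum_i x_i/\operatorname{polylog} n$ requests in expectation, with congestion $2$.

### 3.2 Cells and Hubs

Fix the hierarchy of Theorem 4. We use a threshold $B=\operatorname{polylog} n$ that is chosen last; **no other parameter depends on it** (see Appendix A).

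A cluster $Z$ is *narrow* if $|\operatorname{out}(Z)|\le B$. The root and the leaves are narrow. A request *belongs to* the smallest narrow cluster containing both of its endpoints.

The algorithm picks a depth uniformly at random and serves only requests that belong to clusters of that depth. These clusters are disjoint, and each request will be routed inside its own cluster. Losing a factor $O(h)$, we may therefore consider a single narrow cluster $S$ and the requests that belong to it.

The maximal narrow clusters properly contained in $S$ are its *cells*. They partition $S$. Every request joins two different cells, so the total weight of request endpoints in any cell is at most $B$.

Let $H$ be obtained from $G[S]$ by contracting the cells. The half-edges of the edges of $H$, viewed in $G$, are called *portals*. Thus the degree of a cell in $H$ is its number of portals. If $H$ has fewer than $B$ edges, the total weight is at most $B^2$, and we accept only the first request. Assume from now on that $H$ has at least $B$ edges.

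Every cut $(X,Y)$ of $H$ satisfies
$$|E_H(X,Y)|\ \ge\ \min\{B,\operatorname{vol}X,\operatorname{vol}Y\}/\beta. \tag{1}$$
To see this, match $\min\{B,\operatorname{vol}X,\operatorname{vol}Y\}$ portals of $X$ to portals of $Y$. A cluster $Z$ inside a cell contains at most $|\operatorname{out}(Z)|$ portals. Any other cluster $Z\subsetneq S$ has $|\operatorname{out}(Z)|>B$. So Lemma 5 routes the matching with congestion $\beta$, which gives (1).

Let $\varphi=1/(c\beta\log n)$ for a large constant $c$. A set $C$ of cells is *good* if $\operatorname{vol}C\ge B$ and every partition $(X,Y)$ of $C$ has $|E_H(X,Y)|\ge\varphi\min\{\operatorname{vol}X,\operatorname{vol}Y\}$. Fix a maximal family of disjoint good sets and call them *hubs*. A *part* is a hub or a cell outside the hubs. We also regard parts as vertex sets of $G$.

**Lemma 8.**
1. *Every set $X$ of cells outside the hubs has $|\operatorname{out}_H(X)|\ge\operatorname{vol}X/(4\beta)$. In particular, a hub exists.*
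2. *Every part $C$ is connected, and its portals are $\alpha_1$-well-linked in $G[C]$, where $\alpha_1=\alpha\varphi/3$.*

*Proof.* Suppose $X$ violates the first assertion. Split it repeatedly along partitions that violate the $\varphi$-condition. Charging each cut to its side of smaller volume shows that at most $O(\varphi\log n)\operatorname{vol}X\le\operatorname{vol}X/(8\beta)$ edges are cut. Hence some final piece $Y$ has $|\operatorname{out}_H(Y)|<\operatorname{vol}Y/(2\beta)$.

By (1), either $B<\operatorname{vol}Y$, or $Y$ has more than half of the volume of $H$. In both cases $\operatorname{vol}Y\ge B$. So $Y$ is good, contradicting maximality.

The second assertion holds for a single cell by Theorem 4. For a hub $C$, consider a cut of $G[C]$ with $s$ edges. Move every cell entirely to the side that holds the majority of its portals. At most $s/\alpha$ portals change sides, so the resulting partition of the cells is crossed by at most $s+s/\alpha$ edges. One of its sides therefore has volume at most $(s+s/\alpha)/\varphi$. Before the move, that side had at most $s/\alpha_1$ portals. Connectivity follows because all cells are connected and contain portals. ∎

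Let $\Pi$ be obtained from $G[S]$ by contracting the parts. For a nonempty proper subset $A$ of the hubs, let $c(A)$ be the size of a minimum cut in $\Pi$ separating $A$ from the other hubs. By (1), $c(A)\ge B/\beta$.

Consider the simple random walk on $\Pi$, stopped when it reaches a hub. By Lemma 8 and Cheeger's inequality, its transition matrix on the remaining parts has spectral radius $1-\Omega(1/\beta^2)$. So for some $L=O(\beta^2\log n)$, it stops within $L$ steps with probability at least $7/8$ from every starting point. Set
$$\ell=4L+2,\qquad \varepsilon=1/(12\ell).$$

### 3.3 Switches

Let $p$ and $k_0$ be polylogarithmic parameters, large enough for the next theorem, with $k_0\ge8L^2(\Delta+1)p$. A part is *large* if it has at least $k_0$ portals, and *small* otherwise. Since $B\ge k_0$, all hubs are large.

Partition each large part into connected *classes*, each containing between $p$ and $(\Delta+1)p$ portals. To do so, repeatedly cut off a lowest subtree with at least $p$ portals from a spanning tree, and merge the remainder with an adjacent class. Each small part forms a single class.

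**Theorem 9.** *Every large part $C$ can be partitioned into three connected regions with the following property. For each region $R$, and each set $I\subseteq C$ of vertices from distinct classes, there is a matroid on $I$ such that:*

- *$(1-\varepsilon)\mathbf 1$ lies in its independent set polytope;*
- *for each independent set $I'$, any sequence of disjoint pairs from $I'$ can be connected online in $G[C]$, using every edge at most twice and every edge outside $G[R]$ at most once.*

*Proof.* Let $C$ have $k$ portals. Let $G'$ be an edge-minimal spanning subgraph of $G[C]$ in which the portals are $\alpha_1$-well-linked. Since degrees are bounded, $G'$ has treewidth $\Omega(\alpha_1k)$. Apply Theorem 6 to $G'$ with $r=3(\gamma+1)$ and $w=k/\operatorname{polylog} n$. We first check that the lanes are well connected to the portals.

**Claim 10.** *There are at least $w/4$ edge-disjoint paths in $G'$ from vertices carrying portals to distinct vertices of $A_1$.*

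*Proof.* All cuts here are taken in $G'$. If the claim fails, the max-flow min-cut theorem gives a portal-free set $Y$ with $|\operatorname{out}(Y)|<w/4$ and $|A_1\cap Y|>3w/4$. Choose such a $Y$ minimal under inclusion. No vertex of $A_1$ is isolated, so $Y$ spans an edge $e$.

By the minimality of $G'$, deleting $e$ violates well-linkedness at some set $X$ with $e\in\operatorname{out}(X)$. Then $X$ has the smallest boundary among all sets containing the same portals. In particular, $|\operatorname{out}(X\cup Y)|\ge|\operatorname{out}(X)|$, and submodularity gives $|\operatorname{out}(Y\cap X)|\le|\operatorname{out}(Y)|$. The same argument for the complement of $X$ gives $|\operatorname{out}(Y\setminus X)|\le|\operatorname{out}(Y)|$.

Both sets are proper subsets of $Y$, so each contains at most $3w/4$ vertices of $A_1$. Since $A_1$ is $1$-well-linked and both boundaries are below $w/4$, each in fact contains fewer than $w/4$. This contradicts $|A_1\cap Y|>3w/4$. ∎

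*The regions.* Divide $S_1,\dots,S_r$ into three blocks of $\gamma+1$ consecutive sets. Together with the lane segments between its sets, each block is connected, and the three blocks are disjoint. Extend them to a partition of $C$ into three connected regions.

Fix a region $R$. Let $S'_1,\dots,S'_{\gamma+1}$ be its block, with entry sets $A'_1,\dots,A'_{\gamma+1}$. Restrict the lanes to their segments from $A'_1$ to $A'_{\gamma+1}$, and call the vertices of $A'_{\gamma+1}$ *sinks*.

*The matroid.* Declare a subset of $I$ independent if it can be joined to distinct sinks by edge-disjoint paths in $G[C]$. This defines a gammoid.

All portals can simultaneously send one unit each to the sinks, with load at most $\beta_1=\operatorname{polylog} n$ on every edge and every sink. Indeed, by well-linkedness they can spread their flow evenly over the starting points of the paths of Claim 10, with congestion $O(k\log n/(\alpha_1w))$. The flow then follows these paths and the original lanes.

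Now let each vertex of $I$ spread one unit evenly over the portals of its class, along a spanning tree of the class. Each portal receives at most $1/p$ and forwards it to the sinks. If $p\ge\beta_1/\varepsilon$, every edge and every sink has load at most $1+\varepsilon$. Scaling by $1-\varepsilon$ gives a feasible flow. By flow integrality, $(1-\varepsilon)\mathbf 1$ lies in the polytope.

*The switch.* Let $I'$ be independent. Since $|I'|\le k/p$, a large enough $p$ ensures that $|I'|\le w/4$. By Lemma 7, $I'$ is joined to distinct sinks by paths, called *anchors*, that are edge-disjoint from each other and from the $w-|I'|$ lanes ending at the other sinks.

Play the cut-matching game on an even number, at least $w/2$, of those lanes. In round $j$, answer the bisection with disjoint paths inside $S'_j$ between the corresponding subsets of $A'_j$. This gives an expander $X$ whose vertices are lanes and whose edges are paths.

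Lemma 3 gives $k/\operatorname{polylog} n$ ports in $X$, which is at least $|I'|$ if $p$ is large enough. Inside $S'_{\gamma+1}$, join the sinks of the anchors to the sinks of distinct port lanes by disjoint paths.

To connect two vertices of $I'$, follow their anchors and these last paths to two ports, and connect the ports in $X$ by Lemma 3. Each anchor, lane and connecting path is used by at most one pair. The anchors and the lanes of $X$ are edge-disjoint, so they contribute at most $1$ to the load of an edge. The paths inside the sets $S'_j$ are also edge-disjoint, and they all lie in $G[R]$. ∎

### 3.4 Routing in Highly Connected Graphs

In this subsection we prove Theorem 2. Take the hierarchy of Theorem 4 for $M$.

Consider a cut of $M[Z]$ with $s$ edges, where $Z$ is a non-leaf cluster. One side $X$ contains at most $s/\alpha$ half-edges of $T_Z$. Hence $K\le|\operatorname{out}_M(X)|\le s+s/\alpha$, and so $M[Z]$ is $(\alpha K/2)$-edge-connected.

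Give each edge of $M$ one of $h\gamma$ colors uniformly at random. Independently, mark each edge with probability $q_0=\alpha/(8h\gamma)$. For a large enough $K=\operatorname{polylog} n$, Chernoff bounds and (T1) show that some outcome has both of the following properties.

- Every cut of every $M[Z]$, of size $s$, has at least $s/(2h\gamma)$ edges of each color. Moreover, one of its sides has at most $2q_0s/\alpha$ marked half-edges of $T_Z$.
- For each cluster $Z$, at least $q_0|\operatorname{out}(Z)|/2$ edges of $\operatorname{out}(Z)$ are marked.

For each non-leaf cluster $Z$, create two nodes for every marked half-edge of $T_Z$, located at the same vertex as the half-edge. Since $4q_0s/\alpha=s/(2h\gamma)$, these nodes are $1$-well-linked in every color class of $M[Z]$. So any bisection of them can be matched by edge-disjoint paths of any prescribed color.

Play the cut-matching game on these nodes, using a different color for each combination of depth and round. We obtain an expander $X_Z$ for every $Z$. All edges of all these expanders correspond to edge-disjoint paths in $M$, which we call *shortcuts*.

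The algorithm accepts a request if its endpoints can be joined by at most $D$ unused shortcuts, where $D=\operatorname{polylog} n$ is specified below. A request with equal endpoints is always accepted.

For the analysis, route the weights $x_i$ by the scheme of Appendix B, with $\partial Z$ replaced by its nodes and $M[Z]$ replaced by $X_Z$. Each node has demand $O(1/q_0)$ in $X_Z$. So we obtain a flow on the shortcuts with congestion $\eta=\operatorname{polylog} n$, whose paths have at most $D=\operatorname{polylog} n$ shortcuts each.

Suppose the algorithm accepts $a$ requests. Every flow-path of a rejected request contains one of the at most $aD$ used shortcuts. Thus $\sum_i x_i\le a+aD\eta$. ∎

### 3.5 Finding the Routing

We return to the cluster $S$ and proceed in three steps. The first constructs candidate links, the second selects links that the switches can serve, and the third handles the requests.

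**Step 1: Candidate Links.** The *walk from a vertex $v\in S$* is the stopped random walk on $\Pi$ that starts at the part of $v$. It leaves each part at a vertex called an *exit*, and enters the next part at an *entry*. We count $v$ as its first entry. If $v$ lies in a hub, the walk is empty.

A walk is *clean* if it stops within $L$ steps, and each of its exits from a large part lies in a different class from all its earlier entries. Two walks are *compatible* if no class of a large part contains an exit of both.

An exit from a large part falls into a given class with probability at most $(\Delta+1)p/k_0\le1/(8L^2)$. So a walk is clean with probability at least $\frac12$. A *tail* from $v$ is the walk from $v$ conditioned on being clean. By the same estimate, a random tail is compatible with any fixed tail with probability at least $\frac34$.

We perform the following trials independently.

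- For every edge of $\Pi$, draw tails from its two endpoints in $G$, and join them by the edge.
- For every non-hub part with $k$ portals, and every ordered pair of its portals, do the following with probability $1/k$: draw tails from their two locations, and join them in that part.

If the two tails are compatible and end in different hubs, erase the loops of the combined walk. The resulting simple path in $\Pi$ is a *hub link*.

We also need links for the terminals. A *territory* is either a small part, or a connected component of the intersection of a cell with a region of a large part. Give each territory a *root* vertex, chosen to carry a portal if possible. A territory without a portal is an entire region, so each part has at most three of these.

For each territory, draw a tail from its root and erase its loops. This is the territory's *terminal link*, and the hub in which it ends is the territory's *home*.

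The *ends* of a link are the endpoints in $G$ of its edges, together with the root in the case of a terminal link. A link has at most $\ell$ ends, and it *uses* the classes that contain them.

A link has one end in each hub it visits and two ends in every other part it visits. In a large part, these two ends lie in different classes. Indeed, after loop erasure they are either an entry and a later exit of one clean tail, or exits of two compatible tails.

**Lemma 11.** *Some outcome of Step 1 has both of the following properties.*
1. *Every class is used by at most $\chi=O(k_0L)$ links.*
2. *For every nonempty proper subset $A$ of the hubs, at least $c(A)/8$ hub links have exactly one end in $A$.*

*Proof.* The expected number of tails that start in a non-hub part is at most a constant times its degree. The degree measure is stationary for the walk, and conditioning at most doubles probabilities. So each edge of $\Pi$ lies on $O(L)$ links in expectation. A class has at most $k_0$ portals and at most $k_0+3$ roots. The first property follows with high probability from the Chernoff bound.

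For the second, fix $A$. Let $y_a$ be the probability that a tail from the location of portal $a$ ends in $A$. Consider a trial that draws tails at portals $a$ and $b$, with $y_a\ge y_b$. It produces a link crossing $A$ with probability at least
$$\begin{cases}(1-y_b)(y_a-\tfrac14) & \text{if } y_a\ge\tfrac12,\\[2pt] y_a(1-y_b-\tfrac14) & \text{otherwise.}\end{cases}$$
In both cases this is at least $(y_a-y_b)/4$.

Let $\bar y_C$ be the average of $y_a$ over the portals of a part $C$. It equals $1$ on the hubs in $A$ and $0$ on the other hubs. For a part with $k$ portals,
$$\sum_a|y_a-\bar y_C|\le\frac1k\sum_{a,b}|y_a-y_b|.$$
By the triangle inequality, the expected number $W(A)$ of crossing links therefore satisfies
$$4W(A)\ \ge\sum_{CC'\in E(\Pi)}|\bar y_C-\bar y_{C'}|\ \ge\ c(A).$$
The last inequality follows by cutting $\bar y$ at a uniformly random threshold.

The function $W$ is the cut function of a weighted graph on the hubs, with minimum cut at least $B/(4\beta)$. The trials are independent. So for large enough $B$, the Chernoff bound and (T1) show that, with high probability, every $A$ is crossed by at least $W(A)/2$ links. ∎

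We fix such an outcome.

**Step 2: Selecting the Links.** Two links *conflict* if they use a common class. Each link conflicts with at most $d=\ell\chi$ others. Let $q=1/(4d)$, and make the following random choices.

1. In each large part, choose one of the three regions uniformly and independently.
2. Sample each link independently with probability $q$. A sampled link is *selected* if no conflicting link is sampled.
3. In each large part, the ends of the selected links lie in distinct classes, so Theorem 9 defines a matroid on them. Apply (T3) to the direct sum of these matroids, and discard every link that has an end in the removed set.

The remaining links are *active*. In every large part their ends form an independent set, and we install the switch of Theorem 9 for it. Let $M$ be the graph whose vertices are the hubs and whose edges are the active hub links.

**Lemma 12.** *Condition on any choice of the regions.*
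1. *With probability at least $1-1/n$, every $A$ satisfies $|\operatorname{out}_M(A)|\ge q\,c(A)/32\ge K$.*
2. *Any two distinct non-conflicting links are both active with probability at least $5q^2/12$.*

*Proof.* Suppose $s$ hub links cross $A$. Each is selected with probability at least $q(1-dq)=3q/4$, and these events have a dependency graph of degree $O(d^2)$. By (T2), the number $s'$ of selected crossing links is at least $qs/2$, except with probability $e^{-\Omega(qs/d^2)}$.

These links have at most $\ell s'$ ends, and $6\varepsilon\ell s'=s'/2$. By (T3), at least half of them stay active, except with probability $2^{-s'/2}$.

We have $s\ge c(A)/8\ge B/(8\beta)$. For a large enough $B=\operatorname{polylog} n$, (T1) applied to the graph of all hub links gives the first assertion.

Two non-conflicting links are both selected with probability at least $q^2(1-2dq)=q^2/2$. Given this, one of them is discarded with probability at most $2\ell\varepsilon=1/6$. ∎

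**Step 3: Serving the Requests.** The endpoints of a request lie in different cells, and hence in different territories. The request is *local* if the two terminal links conflict, and *global* otherwise. We toss a fair coin and serve only one of the two kinds.

*Local requests.* The *footprint* of a territory is the union of the cells that meet a class used by its terminal link. It is connected and contains the territory.

A class that meets a cell contains a portal of that cell. So each footprint has $O(\ell p)$ cells, and each cell meets at most $B$ classes and lies in at most $B\chi$ footprints.

The two footprints of a local request intersect. We accept the request if they are disjoint from the footprints of all previously accepted requests, and route it inside their union. These paths are disjoint. Each accepted request causes the rejection of weight at most $O(\ell p)\cdot B\chi\cdot B$. We therefore accept at least a $1/\operatorname{polylog} n$ fraction of the local weight.

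*Global requests.* A global request is *eligible* if all of the following hold:

- the event in Lemma 12(1) occurs;
- both of its terminal links are active;
- neither of its territories lies in a chosen region.

The last condition holds with probability at least $\frac13$. So each global request is eligible with probability at least $5q^2/36-1/n\ge q^2/10$.

When an eligible request arrives and both its terminal links are unused, we *forward* the pair of their homes to the algorithm of Theorem 2 on $M$. If that algorithm accepts, so do we. All other requests are rejected.

The path of an accepted request runs from $s_i$ to the root of its territory, staying inside the territory. It then follows the terminal link, the hub links chosen in $M$, and the other terminal link, and finishes inside the territory of $t_i$. In a large part, consecutive ends are connected through the switch. In a small part, they are connected by an arbitrary path. Any cycles are erased.

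We now bound the congestion. Active links use disjoint classes, and each is used by at most one request. So every edge of $\Pi$ is used at most once, and every small part is visited by at most one link. In a small part we may take a simple path, so its edges are used at most once.

In a large part, every end is used at most once, so Theorem 9 applies. The switch uses each edge of the chosen region at most twice and every other edge at most once. The paths inside territories are disjoint and avoid the chosen region. The total congestion is therefore at most $2$.

It remains to count the accepted requests. Let their number be $a$. A territory carries weight at most $B$, so the eligible requests that are not forwarded have total weight at most $2Ba$.

Fix a nonempty proper subset $A$ of the hubs, and a cut of size $c(A)$ in $\Pi$ that separates $A$ from the other hubs. If the homes of a request are separated by $A$, then this cut either separates its endpoints or is crossed by one of its terminal links.

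- Requests of the first type have weight at most $\beta c(A)$, by Lemma 5.
- Requests of the second type have weight at most $\chi B\,c(A)$, since each edge lies on at most $\chi$ links.

By Lemma 12(1), the weights of the forwarded requests, multiplied by $q/(32(\beta+\chi B))$, satisfy the cut condition of Theorem 2 in $M$. That algorithm is deterministic, so its guarantee holds even though its input depends on its earlier decisions. Hence the forwarded weight is at most $a\cdot\operatorname{polylog} n$, and so is the total eligible weight.

Taking expectations, we accept at least a $q^2/\operatorname{polylog} n=1/\operatorname{polylog} n$ fraction of the global weight. Together with the local case and the reductions in Sections 3.1 and 3.2, this proves Theorem 1. ∎

## Appendix A. Table of Parameters

Each parameter, or its reciprocal, is polylogarithmic in $n$. Each depends only on $n$ and on parameters listed before it.

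| Parameter | Role |
|---|---|
| $\gamma$ | Number of cut-matching rounds |
| $h,\ \alpha,\ \beta$ | Depth, well-linkedness and routing congestion of the hierarchy |
| $K$ | Connectivity required by Theorem 2 |
| $\varphi,\ \alpha_1$ | Conductance of hubs; well-linkedness of parts |
| $L,\ \ell,\ \varepsilon$ | Length of tails; ends per link; probability of removing an end |
| $p$ | Minimum number of portals in a class of a large part |
| $k_0$ | Minimum number of portals in a large part |
| $\chi,\ d,\ q$ | Links per class; conflicts per link; sampling rate |
| $B$ | Threshold for narrow clusters, large enough for Lemmas 11 and 12 |

## Appendix B. Proof of Lemma 5

Consider a pair $(s,t)$, and let $Z_0\subseteq S$ be the smallest cluster containing both. Let $\{s\}=Z_j\subset\dots\subset Z_1\subset Z_0$ be the chain of clusters containing $s$.

Start with the demand of the pair spread uniformly over $\partial Z_j$. For $i=j-1,\dots,1$, move it inside $G[Z_i]$ from the uniform distribution on $\partial Z_{i+1}$ to the uniform distribution on $\partial Z_i$. Do the same from $t$, and join the two resulting distributions inside $G[Z_0]$.

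Only pairs separated by a cluster $Z$ are spread over $\partial Z$, so each half-edge of $\partial Z$ receives at most one unit in this role. Each half-edge of $T_Z$ therefore has demand at most $2$ in the flow problem inside $G[Z]$. That problem can be solved with congestion $O(\log n/\alpha)$. Every edge lies inside at most $h$ clusters, so $\beta=O(h\log n/\alpha)$ suffices. ∎

## Appendix C. Proof of Lemma 7

Let $\mathcal Q$ be the given paths from $I$. Attach a pendant edge to the last vertex of each path of $\mathcal P$, and extend all paths of $\mathcal P$ and $\mathcal Q$ by these edges.

Form a bipartite multigraph on $\mathcal Q$ and $\mathcal P$, with one edge for every edge of the graph shared by two paths. A path of $\mathcal Q$ prefers shared edges nearer to its start, and a path of $\mathcal P$ prefers those nearer to its end. Take a stable matching. Every $Q\in\mathcal Q$ is matched, because its pendant edge is the first choice of some path of $\mathcal P$.

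If $Q$ is matched to $P$ through an edge $f$, follow $Q$ until it reaches an endpoint of $f$, and then follow $P$ to its end. Let $\mathcal P'$ be the set of matched paths of $\mathcal P$.

Consider an edge that precedes the matching edge on some $Q$. It cannot lie on an unmatched path of $\mathcal P$, or after the matching edge on a matched one, since it would then block the matching. It is also not the matching edge of another path of $\mathcal Q$, since those paths are edge-disjoint. Hence the new paths are edge-disjoint from each other and from $\mathcal P\setminus\mathcal P'$. ∎
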